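\documentclass[11pt,leqno]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}

\def\vp{\varepsilon}
\def\MM{\mathbb M}
\def\EE{\mathbb E}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\D{\mathcal D}
\def\R{\mathcal R}
\def\ot{\otimes}
\def\vt{\mathbin{\overline\otimes}}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\tr{\operatorname{tr}}
\def\id{\mathrm{id}}
\def\dm{\,d\mathsf m}

\begin{document}

\title{The Operator Hilbert Space $OH$ and the Flow of Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $OH$ embeds completely isomorphically into the predual of a von Neumann algebra if and only if the flow of weights of that algebra has an invariant normal state, and that the distortion can then be made arbitrarily close to $1$. We also construct a completely isometric embedding, and show that none exists for an injective algebra. These results extend to the column spaces $C_q$ inside $L_p$. As a by-product, for $1\le p<q\le2$, every non-commutative $L_q$-space embeds completely isometrically into a non-commutative $L_p$-space.
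\end{abstract}

\centerline{--------------------}
\bigskip

Junge \cite{J1} discovered that the operator Hilbert space $OH$ of \cite{P1} embeds completely isomorphically (c.i.) into the predual of some von Neumann algebra, and Pisier \cite{P3} proved that such an algebra is never semi-finite. The purpose of this note is to find exactly which algebras can occur, and with which constant.

Both results have been extended. Semi-finite algebras are also excluded for embeddings of $C_q$ \cite{P4,X1} and of $\ell_q$ \cite{JP} into $L_p$. Recently Huang and Sukochev \cite{HuS} showed that no type III predual embeds into a semi-finite one, even as a Banach space. None of these theorems excludes a target algebra of type III. In the other direction, Junge \cite{J2} embedded $OH$ into the predual of the injective ${\rm III}_1$ factor $R_\infty$, and Haagerup and Musat \cite{HM1} obtained the constant $\sqrt2$. They also proved in \cite{HM2} that a type III factor with separable predual contains $R_\infty$ with expectation as soon as its flow of weights has an invariant normal state. We show that, for an arbitrary algebra, the existence of such a state is \emph{necessary} for embedding $OH$, and that it gives the constant $1+\vp$. In particular there are injective factors of type ${\rm III}_0$ whose predual does not contain $OH$.

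In the commutative theory, Gaussian and stable variables give \emph{isometric} embeddings of $\ell_2$ and $L_q$ into $L_p$ for $p<q\le 2$. The existence of completely isometric analogues was left open in \cite{P4} for $OH$ and in \cite{JP} for $L_q$. We answer both questions affirmatively. Like \cite{P4,X1}, we use a form of the generalized circular systems of \cite{Sh}. The new point is that, for a suitable power weight, their $L_p$-norm can be computed exactly: their Dyson equation is the Euler equation of the infimum that gives the norm of $OH$.

We now fix the notation, referring to \cite{P2,T,VDN} for background. Let $\wt M$ be the core of a von Neumann algebra $M$, with its trace $\tau$ and its dual action $\theta$, so that $\tau\circ\theta_s=e^{-s}\tau$. The \emph{flow of weights} is the restriction of $\theta$ to the centre $Z$ of $\wt M$. Haagerup's space $L_p(M)$ consists of the $\tau$-measurable $X$ with $\theta_s(X)=e^{-s/p}X$, and we identify a normal functional with its density in $L_1(M)$. If $\A$ has a trace, the core of $\A\vt M$ is $\A\vt\wt M$. Product traces are again denoted by $\tau$, and the matrix algebra $\MM_n$ carries its usual trace unless we say otherwise. For $X\in L_p(M)$ and a continuous non-decreasing function $f$ with $f(0)=0$, we have
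\begin{equation}\label{dist}
\tau f(|X|)=\|X\|_p^p\int_0^\infty f(t)\,p\,t^{-p-1}dt .
\end{equation}
If projections $e_i\in\wt M$ increase to a projection $e$ with $eXe=X$, then
\begin{equation}\label{cut}
\tau f(|e_iXe_i|)\uparrow\tau f(|X|).
\end{equation}
Indeed, the singular numbers $\mu_t(X)$ vanish at infinity, so $e_iXe_i\to X$ in measure, and $\mu_t$ is lower semi-continuous \cite{FK}.

Following \cite{HS}, we attach to each positive normal functional $\psi$ on $\MM_n(M)$ its \emph{spectral functional}
\[
\wh\psi(z)=\tau\big(z\,1_{(1,\infty)}(\psi)\big)\qquad(z\in Z).
\]
The map $\psi\mapsto\wh\psi$ is order preserving and additive on block diagonal sums. For $\lambda>0$, and for any rectangular matrix $Y$ over $L_p(M)$,
\begin{equation}\label{hat}
\|\wh\psi\|=\|\psi\|,\qquad \wh{\lambda\psi}=\lambda\,\wh\psi\circ\theta_{\log\lambda},\qquad \wh{|Y|^p}=\wh{|Y^*|^p}.
\end{equation}

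We give $L_p(M)$ its natural operator space structure, for which $S_p^n[L_p(M)]=L_p(\MM_n\ot M)$. For $p=1$ this is the predual of $M^{op}$, which has the same flow of weights as $M$. The cb-norm of a map can be computed with the norms of $S_p^n[\,\cdot\,]$ in place of those of $\MM_n(\cdot)$ \cite[Lemma 1.7]{P2}.

Throughout, $1\le p<2$ and $1/p+1/p'=1$. We consider operator spaces $E$ with a basis $(\mathbf e_k)$ such that, for finitely many matrices $x_k$,
\begin{equation}\label{norm}
\Big\|\sum x_k\ot\mathbf e_k\Big\|_{S_p[E]}=\inf_{\rho,\sigma}\Big(\sum\|\rho^{-a}x_k\sigma^{-b}\|_r^r\Big)^{1/r}.
\end{equation}
Here $\rho,\sigma$ are invertible density matrices, $a,b>0$, $r\le2$ and $a+b+1/r=1/p$. For $p<q<p'$, the column subspace $C_q$ of the Schatten class $S_q$ satisfies \eqref{norm} with $r=2$ and $2a=1/p-1/q$ \cite{X2}. Recall that $C_2=OH$. For $p<q\le2$, the space $\ell_q$ satisfies \eqref{norm} with $r=q$ and $a=b$ \cite{P2,JP}.

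Choose distinct indices $k(i,j)$ and put
\[
x^{n,m}=n^{-a-1/r}m^{-b-1/r}\sum_{i\le n,\ j\le m}e_{ij}\ot\mathbf e_{k(i,j)} .
\]
This $n\times m$ matrix has norm $1$, and the infimum in \eqref{norm} is attained at scalar $\rho,\sigma$. Indeed, Jensen's inequality gives $\|\rho^{-a}e_{ij}\sigma^{-b}\|_r\ge\rho_{ii}^{-a}\sigma_{jj}^{-b}$ and $\sum_{i\le n}\rho_{ii}^{-ar}\ge n^{1+ar}$, and likewise for $\sigma$.

Our first lemma is a gliding hump argument in the spirit of Kadec and Pe\l czy\'nski. It takes the place of the factorization theorem used in \cite{P3}.

\begin{lem}\label{ui}
Let $E$ satisfy \eqref{norm}, let $u\colon E\to L_p(M)$ be a complete contraction, and let $\varphi$ be a faithful normal state on $M$. Put $Y^{n,m}=(\id\ot u)(x^{n,m})$ and $\varphi_m=m^{-1}{\rm Tr}\ot\varphi$. For every $\vp>0$ there is $\delta>0$ such that, for all $n,m$ and all projections $f\in\MM_m(M)$ and $f'\in\MM_n(M)$,
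\[
\varphi_m(f)<\delta\ \Rightarrow\ \|Y^{n,m}f\|_p<\vp,\qquad
\varphi_n(f')<\delta\ \Rightarrow\ \|f'Y^{n,m}\|_p<\vp .
\]
\end{lem}

\begin{proof}
The two assertions are symmetric. If the first one fails, there are $Y_l=Y^{n_l,m_l}$ and projections $f_l$ with $\varphi_{m_l}(f_l)\to0$ and $\|Y_lf_l\|_p\ge\vp$. For every $y\in L_p(M)$ we have
\begin{equation}\label{small}
m_l^{-1/p}\|(1_{m_l}\ot y)f_l\|_p\to0 .
\end{equation}
Indeed, for $y=z\varphi^{1/p}$ with $z\in M$, H\"older's inequality bounds the left side by $\|z\|\varphi_{m_l}(f_l)^{1/2}$, and these $y$ are dense.

Fix $L$ and put $m=m_1\cdots m_L$. For $l\le L$, let $Y_l$ and $f_l$ act on the $l$-th factor of $\mathbb C^{m_1}\ot\cdots\ot\mathbb C^{m_L}$, and set
\[
Y_l'=(m_l/m)^{1/p}\,Y_l\ot1,\qquad f_l'=f_l\ot1 .
\]
Then $\|Y_l'f_l'\|_p\ge\vp$. For $j>l$, the norm $\|Y_l'f_j'\|_p$ is at most the sum of the numbers $m_j^{-1/p}\|(1_{m_j}\ot y)f_j\|_p$ over the entries $y$ of $Y_l$. By \eqref{small}, after passing once and for all to a subsequence, we have $\sum_{j>l}\|Y_l'f_j'\|_p\le\vp/2$ for all $l\le L$.

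Put $h_l=(1-f_L')\cdots(1-f_{l+1}')$, with $h_L=1$, and $g_l=h_lf_l'$. Since $g_lg_l^*=h_lh_l^*-h_{l-1}h_{l-1}^*$, the row $(g_1,\dots,g_L)$ is a contraction. Also $\|Y_l'-Y_l'h_l\|_p\le\vp/2$, whence $\|Y_l'g_l\|_p\ge\vp/2$. Let $V$ be the column with entries $Y_1',\dots,Y_L'$. Multiplying it by the above row and keeping the diagonal blocks, we find
\[
\|V\|_p\ge L^{1/p}\vp/2 .
\]

On the other hand, $Y_l'$ is the image of $(m_l/m)^{1/p}x^{n_l,m_l}\ot1$. For this matrix the expression in \eqref{norm} equals $1$ at $\sigma=1/m$ and at the scalar density $\rho_l$, because $a+b+1/r=1/p$. We estimate $V$ by \eqref{norm}, with this $\sigma$ and with $\rho=L^{-1}\bigoplus_l\rho_l$. Since $r\le2$, the quantity $\|\cdot\|_r^r$ is subadditive on the blocks of a column. Hence
\[
\|V\|_p\le L^{a+1/r}=L^{1/p-b},
\]
a contradiction for large $L$.
\end{proof}

We can now state the theorem.

\begin{thm}
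Let $1\le p<2$ and let $E=C_q$ with $p<q<p'$, for instance $E=OH$. For any von Neumann algebra $M$, the following are equivalent.
\begin{itemize}
\item[(i)] There are a subspace $F\subset L_p(M)$ and c.b.\ maps $u\colon E\to F$ and $w\colon F\to E$ such that $wu$ is not compact.
\item[(ii)] $E$ embeds c.i.\ into $L_p(M)$.
\item[(iii)] The flow of weights of $M$ has an invariant normal state.
\item[(iv)] For every $\vp>0$ there is an embedding $u\colon E\to L_p(M)$ with $\|u\|_{cb}\|u^{-1}\|_{cb}\le1+\vp$.
\end{itemize}
Moreover, there is an algebra $M$ with separable predual such that $E$ embeds completely isometrically into $L_p(M)$. Such an embedding never exists when $M$ is injective.
\end{thm}

For semi-finite $M$ the flow is the translation flow on $Z(M)\vt L_\infty(\mathbb R)$, so (iii) fails. Thus the theorem of \cite{P3} is a special case.

\begin{proof}
Obviously (iv) implies (i). If (i) holds, there are bounded operators $\alpha,\beta$ on the Hilbert space $E$ with $\beta wu\alpha=\id$. They are c.b.\ because $E$ is homogeneous, so $u\alpha$ gives (ii).

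Assume (ii). The range of the embedding $u$ is separable, hence lies in $eL_p(M)e$ for a $\sigma$-finite projection $e$. The map $z\mapsto ze$ sends $Z$ equivariantly into the centre of the core $e\wt Me$ of $eMe$. So we may replace $M$ by $eMe$, and fix a faithful normal state $\varphi$. Normalize $u$ to be a complete contraction, and choose $\vp>0$ such that $\|Y^{n,m}\|_p^p\ge3\vp$ for all $n,m$. Take $\delta$ from Lemma \ref{ui} and put $C=2/\delta$.

Fix $Y=Y^{n,m}$ and let $\psi=|Y|^p$, so that $3\vp\le\|\psi\|\le1$. Let $\omega=(\psi-C\varphi_m)_+$ and let $f$ be its support. Then $C\varphi_m(f)\le\psi(f)\le1$, so $\varphi_m(f)<\delta$. By H\"older's inequality and Lemma \ref{ui},
\[
\|\omega\|\le\psi(f)\le\|Y\|_p^{p-1}\|Yf\|_p<\vp .
\]
We have $\psi\le C\varphi_m+\omega$. By monotonicity and \eqref{hat}, the spectral functional of $C\varphi_m+\omega$ exceeds that of $C\varphi_m$ by a positive functional $\omega_1$ of norm $\|\omega\|$. Therefore
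\[
\wh\psi\le C\,\wh\varphi\circ\theta_{\log(C/m)}+\omega_1,\qquad\|\omega_1\|<\vp .
\]
The same argument applies to $|Y^*|^p$, which has the \emph{same} spectral functional. It gives
\[
\wh\psi\le C\,\wh\varphi\circ\theta_{\log(C/n)}+\omega_2,\qquad\|\omega_2\|<\vp .
\]
Taking the minimum in the lattice $Z_*$ and using $\|\wh\psi\|\ge3\vp$, we obtain
\[
\|\wh\varphi\wedge(\wh\varphi\circ\theta_s)\|\ge\vp/C
\]
for $s=\log(m/n)$. By continuity this holds for all real $s$.

Let $(U_s)$ be the canonical unitary implementation of the flow on $L_2(Z)$, and let $\xi=\wh\varphi^{\,1/2}$. The last inequality yields $\langle U_s\xi,\xi\rangle\ge\vp/C$ for all $s$. Hence the vector of minimal norm in the closed convex hull of $\{U_s\xi\}$ is non-zero. It is fixed by every $U_s$, so the associated vector state is invariant. This proves (iii).

That (iii) implies (iv) follows from Lemmas \ref{hyp} and \ref{corner} below, since a corner, or a subalgebra with a faithful normal expectation, gives a completely isometric inclusion of $L_p$-spaces. The last two assertions are Lemma \ref{exact} (with $N=\mathbb C$) and Lemma \ref{rigid}.
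\end{proof}

From now on $r=2$, so that $a+b+1/2=1/p$. Let $\A$ be a von Neumann algebra with a faithful normal tracial state. Assume that it contains a circular system $(c_\gamma)$ of variance $1$, and a von Neumann subalgebra $\B$ which is free from this system. For a semi-finite algebra $\mathcal N$, let $\EE$ be the trace preserving expectation of $\A\vt\mathcal N$ onto $\B\vt\mathcal N$. We write
\[
J(t)=t-1-\log t\ge0\qquad(t>0).
\]
The next lemma is an integrated form of the Dyson equation. Formulas of this kind are known for matrix coefficients; see \cite{HLN,MS,K}.

\begin{lem}\label{dyson}
Let $e\in\B\vt\mathcal N$ be a projection of finite trace, and let $X=\sum ey_\gamma c_\gamma z_\gamma e$ be a finite sum with $y_\gamma,z_\gamma\in\B\vt\mathcal N$. Put $\eta(T)=\EE(XTX^*)$ and $\eta'(T)=\EE(X^*TX)$. Let $\D\subset e(\B\vt\mathcal N)e$ be a von Neumann subalgebra with unit $e$ which is invariant under $\eta$ and $\eta'$. Then
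\[
\tau\log(1+X^*X)=\min\big\{\tau J(G)+\tau J(H)+\tau(G\eta(H))\big\},
\]
where $G,H$ run over the positive invertible elements of $\D$. The minimum is attained at a pair with $G^{-1}=e+\eta(H)$ and $H^{-1}=e+\eta'(G)$.
\end{lem}

\begin{proof}
We work in the corner defined by $e$ and write $1$ for $e$. The moments of $X$ under $\EE$ are sums over non-crossing pairings \cite{Sp}. Grouping these according to the partner of the first letter gives
\[
\EE\big((XX^*)^{m+1}\big)=\sum_{i+j=m}\eta\big(\EE((X^*X)^i)\big)\,\EE\big((XX^*)^j\big),
\]
and similarly with $X^*,\eta'$ in place of $X,\eta$. By induction all these moments lie in $\D$. Put $G_t=\EE((1+tXX^*)^{-1})$ and $H_t=\EE((1+tX^*X)^{-1})$. For small $t$, and hence by analyticity for all $t\ge0$, we get $G_t,H_t\in\D$ and
\[
G_t^{-1}=1+t\eta(H_t),\qquad H_t^{-1}=1+t\eta'(G_t).
\]
These equations say that $(G_t,H_t)$ is a critical point of
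\[
\Psi_t(G,H)=\tau J(G)+\tau J(H)+t\,\tau(GXHX^*).
\]
Consequently
\[
\frac d{dt}\Psi_t(G_t,H_t)=\tau(G_t\eta(H_t))=t^{-1}\tau(1-G_t)=\frac d{dt}\,\tau\log(1+tXX^*).
\]
Both functions vanish at $t=0$, so $\Psi_1(G_1,H_1)=\tau\log(1+X^*X)$.

Any other pair is the value at $s=1$ of a path
\[
G(s)=G_1^{1/2}e^{sS}G_1^{1/2},\qquad H(s)=H_1^{1/2}e^{sT}H_1^{1/2},
\]
with $S,T$ self-adjoint. Along this path $\tau\log G(s)$ and $\tau\log H(s)$ are affine, by the multiplicativity of the Fuglede--Kadison determinant. The functions $\tau(G(s))$, $\tau(H(s))$ and $\tau(G(s)XH(s)X^*)$ are Laplace transforms of positive measures. Thus $\Psi_1$ is convex along the path. Its derivative vanishes at $s=0$, so $(G_1,H_1)$ is a minimizer.
\end{proof}

We now construct the embedding. Let $P$ be the injective factor generated by the Cuntz algebra $\mathcal O_2$ in the GNS representation of its KMS state \cite{OP}, and let $D\in L_1(P)$ be this state. The generating isometries satisfy $w_1w_1^*+w_2w_2^*=1$ and $w_iD=2Dw_i$. For $j\ge0$, let $W_j$ consist of the $2^j$ words of length $j$ in $w_1,w_2$, each multiplied by $2^{-j/2}$. For $j<0$, let $W_j$ consist of the adjoints of the words of length $|j|$. In both cases $wD=2^jDw$ for $w\in W_j$, and therefore, for any function $g$,
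\begin{equation}\label{frame}
\sum_{w\in W_j}w\,g(D)w^*=2^{-j}g(2^jD),\qquad \sum_{w\in W_j}w^*g(D)w=g(2^{-j}D).
\end{equation}

Let $\R=\bigotimes\MM_2$ be the hyperfinite ${\rm II}_1$ factor. In its diagonal subalgebra $L_\infty[0,1]$, let $d$ be the function $2/(2-t)$. The law of $d$ has density $2s^{-2}$ on $[1,2]$. Let $N$ be any algebra with a faithful normal tracial state $\tau_N$; for the Theorem only $N=\mathbb C$ is needed. We take $\B=N\vt\R$, and we let $\A$ be the free product of $\B$ with the algebra of a circular system $(c_{k,w})$. Define
\begin{equation}\label{model}
v_k=\sum_{j\in\mathbb Z}\ \sum_{w\in W_j}d^{\,a+1/2}c_{k,w}\,d^{\,b+1/2}\ot D^awD^{b+1/2}\ \in L_p(\A\vt P).
\end{equation}
By \eqref{frame}, the column and row square functions of $(D^awD^{b+1/2})_{w\in W_j}$ are $2^{-aj}D^{1/p}$ and $2^{bj}D^{1/p}$. By the easy half of the Khintchine inequality for $p\le2$, the $j$-th term of \eqref{model} has norm $O(\min(2^{-aj},2^{bj}))$. So the series converges.

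\begin{lem}\label{exact}
There is a constant $c=c(a,b)>0$ such that, for all $n$ and all finite families $(x_k)$ in $\MM_n\ot N$,
\[
\Big\|\sum(1\ot v_k)x_k\Big\|_p=c\,\inf_{\rho,\sigma}\Big(\sum\|\rho^{-a}x_k\sigma^{-b}\|_2^2\Big)^{1/2}.
\]
Here $\rho\in\MM_n$ and $\sigma\in\MM_n\ot N$ are positive, invertible and of trace one for $\tr={\rm Tr}\ot\tau_N$. In particular, for $N=\mathbb C$, the map $\mathbf e_k\mapsto c^{-1}v_k$ is a complete isometry of $C_q$ into $L_p(\A\vt P)$.
\end{lem}

\begin{proof}
Let $X=\sum(1\ot v_k)x_k$ and $K=d\ot D$. Let $I=[1/t_0,t_0]$ with $t_0>1$, and put $e=1_I(K)$. Note that $K$ commutes with the $x_k$ and that $\tau(e)<\infty$. We have
\[
eXe=\sum_{k,w}eK^{a+1/2}\,(c_{k,w}\ot D^{-1/2}w)\,K^{b+1/2}e\,x_k .
\]
Only finitely many terms are non-zero, since $e\le1_{[1/(2t_0),\,t_0]}(D)$. So $eXe$ has the form required in Lemma \ref{dyson}, with $\mathcal N=\MM_n\ot\wt P$.

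Let $d\mathsf m=2\kappa^{-2}d\kappa$ on $(0,\infty)$, and let $g$ be a bounded function supported in $I$. The partial trace of $g(K)$ over $\B$ is $g_0(D)$, where $g_0(t)=\int_1^2g(st)\,2s^{-2}ds$. Since $t^{-1}g_0(t)=\int_t^{2t}g\dm$, formula \eqref{frame} gives
\[
\sum_wD^{-1/2}w\,g_0(D)w^*D^{-1/2}=\sum_ww^*D^{-1}g_0(D)w=\sum_j(2^jD)^{-1}g_0(2^jD)=\int g\dm .
\]
The point is that the result is a scalar. By \eqref{dist} we also have $\tau(g(K))=\log2\int g\dm$.

Let $\D$ be the algebra of all $T(K)$, where $T$ is a bounded $\MM_n\ot N$-valued function on $I$. Put
\[
A_T=(\id\ot\tau_N)\int_I\kappa^{2a+1}T\dm,\qquad B_T=\int_I\kappa^{2b+1}T\dm .
\]
The preceding computation shows that, for $eXe$,
\[
\eta(T)=eK^{2a+1}(\id\ot\tau_N)\Big(\sum x_kB_Tx_k^*\Big),\qquad
\eta'(T)=eK^{2b+1}\sum x_k^*A_Tx_k .
\]
So $\D$ is invariant, and the minimizer $G$ in Lemma \ref{dyson} is $\MM_n$-valued. Write $\Phi(A,B)=\sum\tr(Ax_kBx_k^*)$, which is increasing in each positive variable. We obtain $\tau\log(1+|eXe|^2)=\Lambda_I\log2$, where
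\[
\Lambda_I=\min\Big\{\int_I\tr J(G)\dm+\int_I\tr J(H)\dm+\Phi(A_G,B_H)\Big\},
\]
the minimum being over $\MM_n$-valued $G$ and $\MM_n\ot N$-valued $H$.

To find the limit of $\Lambda_I$, set
\[
F_{a,I}(y)=\int_I\log(1+\kappa^{2a+1}y)\dm,\qquad F^\sharp_{a,I}(t)=\sup_{y\ge0}\,(F_{a,I}(y)-ty).
\]
Let $F_a,F_a^\sharp$ be the same functions with $(0,\infty)$ in place of $I$. By scaling, $F_a(y)$ is a multiple of $y^{1/(2a+1)}$, and so $F_a^\sharp(t)=c_at^{-1/(2a)}$ with $0<c_a<\infty$. The functions $F^\sharp_{a,I}$ are non-negative, convex and non-increasing. They increase to $F_a^\sharp$ with $I$, uniformly on compact subsets of $(0,\infty)$ by Dini's theorem. We claim that, as $t_0\to\infty$,
\begin{equation}\label{limit}
\Lambda_I\to\Lambda=\inf\big\{\tr F_a^\sharp(A)+\tr F_b^\sharp(B)+\Phi(A,B)\big\},
\end{equation}
where $A\in\MM_n$ and $B\in\MM_n\ot N$ are positive and invertible.

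Given such an $A$, let $Q=(F_a')^{-1}(A)$ and $G(\kappa)=(1+\kappa^{2a+1}Q)^{-1}$. Then
\[
\int_0^\infty\kappa^{2a+1}G\dm=A,\qquad\int_0^\infty\tr J(G)\dm=\tr(F_a(Q)-AQ)=\tr F_a^\sharp(A).
\]
Define $H$ from $B$ in the same way. Restricting the integrals to $I$ can only decrease them, so $\Lambda_I\le\Lambda$.

Conversely, for $S\ge0$ the inequality $\tr J((1+S)^{1/2}G(1+S)^{1/2})\ge0$ reads
\[
\tr J(G)+\tr(GS)\ge\tr\log(1+S).
\]
Take $S=\kappa^{2a+1}Q$, integrate over $I$, and choose for $Q$ the optimal function of $A_G$. This gives $\int_I\tr J(G)\dm\ge\tr F^\sharp_{a,I}(A_G)$, and likewise for $H$. Now fix $\vp>0$. Choose $t_1$ with $F_a^\sharp(t_1),F_b^\sharp(t_1)\le\vp$, and then $0<\delta<t_1$ with $2\delta t_1\sum\|x_k\|_2^2\le\vp$. Let $\beta(t)=\max(\delta,\min(t,t_1))$. For all positive $A,B$ we have
\[
\Phi(\beta(A),\beta(B))\le\Phi(A,B)+\vp .
\]
For $I$ large we have $F_a^\sharp\circ\beta\le F^\sharp_{a,I}+\vp$ on all of $(0,\infty)$, and the same for $b$. Testing $\Lambda$ at $(\beta(A_G),\beta(B_H))$ yields $\Lambda\le\Lambda_I+(2n+1)\vp$. This proves \eqref{limit}.

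Finally, write $A=\lambda\rho^{-2a}$ and $B=\lambda'\sigma^{-2b}$ with $\lambda,\lambda'>0$, and put $\Sigma=\sum\|\rho^{-a}x_k\sigma^{-b}\|_2^2$. The expression in \eqref{limit} becomes
\[
c_a\lambda^{-1/(2a)}+c_b\lambda'^{-1/(2b)}+\lambda\lambda'\,\Sigma .
\]
Its infimum over $\lambda,\lambda'$ is a positive constant times $\Sigma^{1/(1+2a+2b)}=\Sigma^{p/2}$. By \eqref{dist} and \eqref{cut}, $\Lambda$ is a positive constant times $\|X\|_p^p$. The lemma follows.
\end{proof}

To reach an injective algebra we replace the circular elements by random matrices, with an error that must not depend on the coefficients. Let $(g_\gamma)$ be independent $\nu\times\nu$ matrices with independent complex Gaussian entries of variance $1/\nu$. They are affiliated with $\mathcal G=L_\infty(\Omega;\MM_\nu)$, which we equip with its normalized trace. The moment estimate in the next proof is of the type used in \cite{HT,B}.

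\begin{lem}\label{gauss}
For every $\vp>0$ there is $\nu=\nu(p,\vp)$ with the following property. For every $M$ and every finite family $(z_\gamma)$ in $L_p(M)$, the sums $X=\sum c_\gamma\ot z_\gamma$ and $Y=\sum g_\gamma\ot z_\gamma$ satisfy
\[
\big|\,\|Y\|_p^p-\|X\|_p^p\,\big|\le\vp\|X\|_p^p .
\]
\end{lem}

\begin{proof}
Let $f(t)=\int_0^ts^{-3}\sin^4s\,ds=\sum_{m\ge1}f_mt^{2m}$. This function is bounded and increasing on $[0,\infty)$, and $|f_m|\le4^{2m+2}/(2m+2)!$. The integral in \eqref{dist} is finite for $f$ and for $\log(1+t^2)$. So it suffices to prove
\begin{equation}\label{comp}
|\tau f(|Y|)-\tau f(|X|)|\le\vp_\nu\Psi,\qquad\text{where }\Psi=\tau\log(1+X^*X),
\end{equation}
with universal numbers $\vp_\nu\to0$. We compress by spectral projections $e=1_I(\sum z_\gamma^*z_\gamma+z_\gamma z_\gamma^*)$ and use \eqref{cut}. This reduces \eqref{comp} to coefficients in an algebra $e\wt Me$ of finite trace, whose unit we denote by $1$.

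Let $G,H\le1$ be the minimizers in Lemma \ref{dyson}, with $\B=\mathbb C$. For $0<\delta<1$ put
\[
e_1=1_{[\delta,1]}(G),\qquad e_2=1_{[\delta,1]}(H),\qquad y_\gamma=e_1z_\gamma e_2 .
\]
Each of the three terms in Lemma \ref{dyson} is non-negative. Hence
\begin{gather*}
\tau(1-e_1)+\tau(1-e_2)\le\Psi/J(\delta),\\
\sum\|y_\gamma\|_2^2=\tau(e_1\eta(e_2))\le\delta^{-2}\tau(G\eta(H))\le\delta^{-2}\Psi .
\end{gather*}
Moreover $\sum y_\gamma y_\gamma^*\le\delta^{-1}e_1\eta(H)e_1\le\delta^{-1}e_1G^{-1}\le\delta^{-2}$, and similarly $\sum y_\gamma^*y_\gamma\le\delta^{-2}$.

Let $X'=e_1Xe_2$ and $Y'=e_1Ye_2$. With $t_0=\Psi/J(\delta)$ we have $\mu_{t+t_0}(X)\le\mu_t(X')\le\mu_t(X)$. Therefore
\[
0\le\tau f(|X|)-\tau f(|X'|)\le\|f\|_\infty\Psi/J(\delta),
\]
and the same holds for $Y$ and $Y'$.

By Wick's formula \cite{HT}, $\tau(|Y'|^{2m})=\sum_\pi\nu^{-2g(\pi)}y_\pi$. Here $\pi$ runs over the $m!$ pairings of the starred with the unstarred letters in $y^*_{\gamma_1}y_{\gamma_2}\cdots y^*_{\gamma_{2m-1}}y_{\gamma_{2m}}$, and $y_\pi$ is the sum of the traces of these words over the indices that agree on each pair. The genus $g(\pi)$ is a non-negative integer, and it vanishes exactly when $\pi$ is non-crossing. The non-crossing terms add up to $\tau(|X'|^{2m})$.

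To bound $y_\pi$, single out the pair containing the first letter and write
\[
y_\pi=\sum_{\gamma,\beta}\tau(y_\gamma^*U_\beta\,y_\gamma V_\beta).
\]
The multi-index $\beta$ labels the pairs that join the two remaining subwords, and the other pairs are summed inside $U_\beta$ or $V_\beta$. The row $(U_\beta)_\beta$ is a product with one factor for each of its letters. Up to ampliation and permutation of tensor factors, this factor is the row $(y_\gamma)$ or $(y_\gamma^*)$ at the first occurrence of an index, and the corresponding column at the second. Each factor has norm at most $\delta^{-1}$. The same applies to $(V_\beta)_\beta$. By Cauchy--Schwarz,
\[
|y_\pi|\le\sum_\gamma\|y_\gamma\|_2^2\ \Big\|\sum U_\beta U_\beta^*\Big\|^{1/2}\Big\|\sum V_\beta V_\beta^*\Big\|^{1/2}\le\delta^{-2m}\Psi .
\]
The series $C_\delta=\sum|f_m|\,m!\,\delta^{-2m}$ converges. So we may integrate term by term, and we get $|\tau f(|Y'|)-\tau f(|X'|)|\le C_\delta\nu^{-2}\Psi$. Thus \eqref{comp} holds with
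\[
\vp_\nu=\inf_\delta\big(\|f\|_\infty/J(\delta)+C_\delta\nu^{-2}\big),
\]
which tends to $0$.
\end{proof}

\begin{lem}\label{hyp}
For every $\vp>0$, the space $C_q$ embeds into $L_p(R_\infty)$ with $\|u\|_{cb}\|u^{-1}\|_{cb}\le1+\vp$.
\end{lem}

\begin{proof}
Take $N=\mathbb C$. Approximate $d$ in norm by a dyadic step function $d_L\in\MM_L\subset\R$, and replace $d$ by $d_L$ in \eqref{model}. This multiplies all the $v_k$ on the left and on the right by two fixed operators close to $1$. It therefore changes all matrix norms by a factor close to $1$.

A circular system free from $\MM_L$ has the form $c_\gamma=L^{-1/2}\sum e_{il}\ot c_{\gamma,i,l}$, where the entries form a circular system in the relative commutant \cite{VDN}. So the modified $v_k$ are series in these entries, with coefficients in $L_p(\MM_L\ot P)$. Replace the entries by independent Gaussian matrices. Lemma \ref{gauss}, applied with $M=\MM_n\ot\MM_L\ot P$ to finite pieces of the series, shows that the new series converge and that all matrix norms again change by a factor close to $1$.

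We have obtained an embedding into $L_p(\mathcal G\vt\MM_L\vt P)$. This algebra is contained with expectation in $\R\vt P\vt R_\infty$, which is isomorphic to $R_\infty$ by the uniqueness of the injective ${\rm III}_1$ factor \cite{T}.
\end{proof}

For factors with separable predual the next lemma is due to Haagerup and Musat \cite[Theorem 3.5]{HM2}. We include a proof, along the same lines, to cover all algebras. It rests on the theorem of Haagerup and St\o rmer \cite{HS}: for normal states $\varphi,\psi$ on a $\sigma$-finite von Neumann algebra,
\begin{equation}\label{HSt}
\inf\{\|u\varphi u^*-\psi\|\mid u\text{ unitary}\}=\|\wh\varphi-\wh\psi\| .
\end{equation}

\begin{lem}\label{corner}
If the flow of weights of $M$ has an invariant normal state $\chi$, then some corner of $M$ contains $R_\infty$ as the range of a faithful normal expectation.
\end{lem}

\begin{proof}
The support of $\chi$ is fixed by $\theta$, so it is a central projection of $M$. Passing to a non-zero $\sigma$-finite corner below it, we may assume that $M$ is $\sigma$-finite and that $\chi$ is faithful. Then $M$ has no semi-finite summand. Hence, for each $m$, a row of $m$ isometries identifies $\MM_m\ot M$ with $M$, and by \eqref{hat} this identification preserves spectral functionals. If $\omega$ is a faithful state on $\MM_m$ with eigenvalues $\lambda_i$, then
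\begin{equation}\label{tens}
\wh{\omega\ot\varphi}=\sum\lambda_i\,\wh\varphi\circ\theta_{\log\lambda_i}.
\end{equation}

Start from any normal state on $M$. For $n$ a power of $2$, tensor it with the state having the eigenvalue $n^{-2}2^{-i}3^{-j}$ with multiplicity $2^i3^j$, for $0\le i,j<n$. By \eqref{tens} and the mean ergodic theorem in $L_1(Z,\chi)$, the resulting spectral functionals converge in norm. The limit is invariant under $\theta_{\log2}$ and $\theta_{\log3}$, hence under the whole flow. By \eqref{HSt}, suitable unitary conjugates of a subsequence of these states converge to a normal state $\varphi$, and $\wh\varphi$ is invariant.

Write $R_\infty=\bigotimes_n(\MM_2,\omega_n)$ with faithful states $\omega_n$. By \eqref{tens} and \eqref{HSt}, there are isomorphisms $\alpha_n\colon M\to\MM_2\ot M$ with $\|(\omega_n\ot\varphi)\circ\alpha_n-\varphi\|<2^{-n}$. Define $\pi_n\colon M\to\MM_2^{\ot n}\ot M$ by $\pi_0=\id$ and $\pi_n=(\id\ot\alpha_n)\pi_{n-1}$. The states $(\omega_1\ot\cdots\ot\omega_n\ot\varphi)\circ\pi_n$ converge in norm to a normal state $\psi$. For each $n$, the state $\psi\circ\pi_n^{-1}$ is the tensor product of $\omega_1\ot\cdots\ot\omega_n$ with a state on $M$.

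It follows that the support $e$ of $\psi$ commutes with the increasing matrix algebras $F_n=\pi_n^{-1}(\MM_2^{\ot n}\ot1)$, and that the modular group of $\psi$ on $eMe$ preserves each $F_ne$. These algebras generate a copy of $R_\infty$, and Takesaki's theorem provides the expectation.
\end{proof}

The last lemma shows that $\vp$ cannot be removed from (iv). Its first step, which recovers joint moments from matrix norms, adapts an idea of de la Salle \cite{dlS}.

\begin{lem}\label{rigid}
If $u\colon C_q\to L_p(M)$ is a complete isometry, then $M$ is not injective.
\end{lem}

\begin{proof}
Let $u_k=u(\mathbf e_k)$ and $r_k=|u_k|^2(1+|u_k|^2)^{-1}$. By \eqref{dist}, $r_k\in\wt M\cap L_1(\tau)$. Fix indices $k_1,\dots,k_m$, and let $U={\rm diag}(u_{k_i})$ and $B={\rm diag}(r_{k_i})$. For a Hermitian $z\in\MM_m$ with $\|z\|<1$, we have
\begin{equation}\label{series}
\tau\log\big(1+|U|(1+z)|U|\big)-\tau\log(1+|U|^2)=\sum_{j\ge1}\frac{(-1)^{j-1}}j\,\tau((Bz)^j).
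\end{equation}
Indeed,
\[
1+|U|(1+z)|U|=(1+|U|^2)^{1/2}(1+B^{1/2}zB^{1/2})(1+|U|^2)^{1/2}.
\]
So, after compression by $1_I(|U|)$, identity \eqref{series} expresses the multiplicativity of the determinant. One then lets $I$ increase, using \eqref{cut} on the left and convergence in $L_1(\tau)$ on the right.

By \eqref{dist}, the left side of \eqref{series} is a fixed multiple of $\|U(1+z)^{1/2}\|_p^p-\|U\|_p^p$, so it does not depend on the complete isometry $u$. The same is then true of the homogeneous polynomial $z\mapsto\tau((Bz)^m)$ on all of $\MM_m$. At the cyclic shift, this polynomial equals $m\,\tau(r_{k_1}\cdots r_{k_m})$.

Thus the $r_k$ have the same joint moments as the corresponding elements $r_k'$ for the embedding of Lemma \ref{exact}. Since $\|x\|=\lim\tau(|x|^{2j})^{1/(2j)}$ for bounded integrable $x$, the map $r_k\mapsto r_k'$ extends to an isomorphism of the generated $C^*$-algebras.

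Suppose that $M$ is injective. Then so is $\wt M$, and its standard bimodule $L_2(\tau)$ is continuous for the minimal tensor norm \cite{T}. Put $y_k=r'_{2k}-r'_{2k-1}$. Transferring this continuity through the isomorphism, we get
\begin{equation}\label{amen}
\Big|\sum_{k\le m}\tau(y_k\xi y_k\xi^*)\Big|\le\Big\|\sum_{k\le m}y_k\ot\overline{y_k}\Big\|_{\min}\|\xi\|_2^2
\end{equation}
for every $\xi$ in the $L_2(\tau)$-closure of the algebra generated by the $r_k'$.

By construction, the $r_k'$ are free with amalgamation over $\B\vt\wt P$ and identically distributed over it. Hence the $y_k$ are free self-adjoint contractions with $\EE(y_k)=0$. By the amalgamated Voiculescu inequality \cite[Proposition 7.1]{J1}, the minimal norm in \eqref{amen} is at most $1+2\sqrt m$.

Take $\xi=\EE(y_1^2)$. This is admissible: the $y_k^2-\xi$ are orthogonal and of equal norm, so $\xi$ is the $L_2$-limit of the averages of the $y_k^2$. All the terms on the left of \eqref{amen} are equal to $\|\xi^{1/2}y_1\xi^{1/2}\|_2^2$. Letting $m\to\infty$, we see that this number vanishes. Since $\EE$ is faithful, $y_1$ is supported under the support of $\xi$, and so $y_1=0$.

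This means that $|v_1|=|v_2|$, so the column with entries $v_1,v_2$ has norm $2^{1/2}\|v_1\|_p$. But by Lemma \ref{exact} and the value of $\|x^{2,1}\|$, its norm is $2^{a+1/2}\|v_1\|_p$. This is a contradiction.
\end{proof}

We finish with the isometric form of the embedding theorem of Junge and Parcet \cite{JP}. As in their work, the row and column directions are treated separately.

\begin{cor}
Let $1\le p<q\le2$. For every von Neumann algebra $N$ there is a von Neumann algebra $M$ such that $L_q(N)$ embeds completely isometrically into $L_p(M)$.
\end{cor}

\begin{proof}
For $q=2$, the space $L_2(N)$ is an operator Hilbert space, and Lemma \ref{exact} applies with $k$ in an arbitrary index set. So assume $q<2$. Let $1\le s<q$ and $a=1/s-1/q$. We claim that there are an algebra $N'$ and a linear map $T\colon L_q(N)\to L_s(N')$ such that
\begin{equation}\label{one}
\|(\id\ot T)Y\|_s=\inf_\rho\|(\rho^{-a}\ot1)Y\|_q\qquad(Y\in\MM_n\ot L_q(N),\ n\ge1).
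\end{equation}
The right side is continuous in $Y$, as one sees by replacing $\rho$ with $(1-\delta)\rho+\delta/n$.

If $N$ has a faithful normal tracial state, apply Lemma \ref{exact} with the exponent $s$ and with $b=1/q-1/2$, and put $T(y)=c^{-1}v_1y$ for $y\in N$. By H\"older's inequality and its equality case, $\inf_\sigma\|V\sigma^{-b}\|_2=\|V\|_q$ for $V\in\MM_n\ot N$. So \eqref{one} holds for bounded $Y$, and then for all $Y$ by density.

For general $N$ we use Haagerup's reduction theorem (\cite{HJX}, see also \cite{X2}). It embeds $L_q(N)$ into a larger $L_q$-space in which conditional expectations $E_i$, onto subalgebras $N_i$ having faithful normal tracial states, converge pointwise to the identity. Let $T_i$ be the map just constructed for $N_i$. Then $T(y)=(T_iE_iy)_i$ takes its values in an ultraproduct of $L_s$-spaces. By \cite{R}, this ultraproduct is again an $L_s$-space, compatibly with matrix amplifications. This proves the claim.

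Now choose $2a=1/p-1/q$ and $1/s=1/q+a$, so that $1/p=1/s+a$. Apply the claim a second time, to $L_s(N')$, and take adjoints. This gives $T'\colon L_s(N')\to L_p(M)$ with $\|(\id\ot T')V\|_p=\inf_\sigma\|V(\sigma^{-a}\ot1)\|_s$. Since $\id\ot T$ is an $\MM_n$-bimodule map,
\[
\|(\id\ot T'T)Y\|_p=\inf_{\rho,\sigma}\|(\rho^{-a}\ot1)Y(\sigma^{-a}\ot1)\|_q .
\]
By \cite[Theorem 1.5]{P2}, the right side is the norm of $Y$ in $S_p^n[L_q(N)]$.
\end{proof}

\noindent{\it Remarks.}
\begin{itemize}
\item[(i)] Condition (iii) of the Theorem holds for all factors of type ${\rm III}_\lambda$ with $0<\lambda\le1$. Every properly ergodic flow is the flow of weights of an injective ${\rm III}_0$ factor \cite{T}. Choosing one that preserves an infinite $\sigma$-finite measure, we obtain a type III factor whose predual does not contain $OH$. By \cite[Theorem 1.2]{HM2} and our Theorem, if $M$ is an injective type III factor with separable predual, then $M_*$ contains $OH$ c.i.\ exactly when it is completely isomorphic to $(R_\infty)_*$.

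\item[(ii)] The proof that (ii) implies (iii) used only \eqref{norm}. So, for $p<q\le2$, condition (iii) is also necessary for a c.i.\ embedding of $\ell_q$, and hence of any infinite-dimensional $L_q(N)$, into $L_p(M)$. This sharpens \cite[Theorem D]{JP}. Conversely, by \cite{JP}, the spaces $\ell_q$ and $S_q$ embed c.i.\ into $L_p$ of an injective algebra. That algebra may be taken with separable predual, and it then sits in $R_\infty$ with expectation. By Lemma \ref{corner}, (iii) is therefore sufficient for these spaces too. For $q<2$ we have not proved that their distortion in such an $L_p(M)$ can be taken close to $1$.

\item[(iii)] By \cite{LSWW}, the states with an invariant spectral functional are the embezzling states of quantum information theory. Thus, for $\sigma$-finite $M$, the predual contains $OH$ c.i.\ if and only if $M$ has an embezzling state.

\item[(iv)] We have not characterized the algebras that admit a completely isometric embedding of $OH$. The Theorem shows that such algebras exist, that they satisfy (iii), and that they are not injective.
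\end{itemize}

\end{document}
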